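\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\calclayout

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fz}{\mathfrak{z}}
\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\frob}{Frob}
\DeclareMathOperator{\cl}{Cl}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\cores}{cor}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
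\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The finite presentation problem]{The finite presentation problem for unramified Galois groups over cyclotomic $\Z_p$-extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G(K_\infty)$ be the Galois group of the maximal unramified pro-$p$ extension of the cyclotomic $\Z_p$-extension of a number field $K$. This group is finitely generated exactly when the $\mu$-invariant vanishes, and it has been asked whether it is always finitely presented. We show that the answer is negative for every prime $p$. In fact, finite presentation fails for almost all cyclic fields of degree $p$ and for almost all cyclotomic fields. For almost all cyclic fields of degree $p$ we also identify the Schur multiplier of $G(K_\infty)$ with the module of norm coherent units.
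\end{abstract}

\maketitle

\section*{Introduction}

Let $p$ be a prime and let
\[ K=K_0\subset K_1\subset\dots\subset K_\infty \]
be the cyclotomic $\Z_p$-extension of a number field $K$. For an algebraic extension $M$ of $\Q$, let $\cL(M)$ be the maximal pro-$p$ extension of $M$ that is unramified at all finite and infinite places, and put $G(M)=\gal(\cL(M)|M)$. The group
\[ G(K_\infty)=\varprojlim G(K_n) \]
is the main object of Ozaki's non-abelian Iwasawa theory \cite{Oza07}, \cite{Oza17}. Its abelianization is the classical Iwasawa module, so it is finitely generated if and only if $\mu=0$. By the theorem of Ferrero and Washington \cite{FW79}, this is the case whenever $K$ is abelian over $\Q$.

Shafarevich \cite{Sha63} proved that each $G(K_n)$ is finitely presented. His bound for the number of relations involves the unit rank of $K_n$, and so it says nothing in the limit. On the other hand, the geometric analogue of $G(K_\infty)$ is the pro-$p$ fundamental group of a smooth projective curve over $\overline{\F}_q$, which has at most one relation. This leads to the following question, for which we refer to \cite{Miz07} and \cite{Miz10}:
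\begin{center}
\emph{Is $G(K_\infty)$ always a finitely presented pro-$p$ group?}
\end{center}

The answer is positive in several cases where the group is small. Okano \cite{Oka06} and Mizusawa and Ozaki \cite{MO10} determined the imaginary quadratic fields for which $G(K_\infty)$ is abelian. Sharifi \cite{Sha08} proved that it is abelian for $K=\Q(\zeta_p)$ and $p<1000$, and Mizusawa \cite{Miz10} computed presentations in some metabelian families. In the other direction, Ozaki \cite{Oza11} realized every countably generated pro-$p$ group as $G(M)$, but he allows $M$ to be an arbitrary algebraic extension of $\Q$. To our knowledge, no counterexample over a cyclotomic $\Z_p$-extension was known. We show that counterexamples exist for every $p$, and that in natural families they are the rule. Here ``almost all'' means all but a set of natural density zero.

\begin{theorem*}
Let $p$ be any prime number.
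\begin{enumerate}[label=(\alph*)]
\item The group $G(K_\infty)$ is finitely generated but not finitely presented for almost all cyclic fields $K$ of degree $p$, ordered by conductor, and for almost all cyclotomic fields $K=\Q(\zeta_m)$, ordered by $m$.
\item There are eight primes with the following property. If $K$ is any number field in which all ramification indices above these primes are divisible by $p$, then $G(K_\infty)$ is not finitely presented.
\item For almost all cyclic fields $K$ of degree $p$, the group $G(K_\infty)$ has cohomological dimension $2$ and
\[ H_2(G(K_\infty),\Z_p)\cong\varprojlim_n\,\bigl(O_{K_n}^\times\otimes\Z_p\bigr). \]
\end{enumerate}
\end{theorem*}

For $p=2$ the theorem covers almost all real and almost all imaginary quadratic fields. Explicit counterexamples are the two fields
\[ \Q\bigl(\sqrt{\pm\,5\cdot13\cdot29\cdot61\cdot83\cdot211\cdot251\cdot683}\,\bigr). \]

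The idea of controlling a Galois group through the initial forms of its relations, which are given by power residue symbols, goes back to Koch \cite{Koc02} and to Labute's mild groups \cite{Lab06}. We use it in the associative form of Anick \cite{Ani82} and Forr\'e \cite{For11}. Blondeau, Lebacque and Maire \cite{BLM13} and Mizusawa \cite{Miz19} applied mildness to tamely ramified extensions of $K_\infty$, whose Galois groups over $K$ are finitely presented. At finite level, Vogel \cite{Vog26} recently found mild groups $G(K)$ for imaginary quadratic fields. The link between relations of $G(K)$ and units that are not universal norms is studied by Hajir, Maire and Ramakrishna \cite{HMR21}. They prove that for $p=2$ the units contribute one relation for almost all imaginary quadratic fields. Part (c) says that over $K_\infty$ all norm coherent units contribute.

Our situation presents two difficulties. Removing tame ramification introduces torsion, so the presentations we meet are not mild. Moreover, we have to control infinitely many relations, of increasing degree, by finitely many conditions on primes. We choose the primes in such a way that the initial forms of the relations define an amalgam of two algebras over a free subalgebra of infinite rank. The model is the well-known subgroup of a product of two free groups that is finitely generated but not finitely presented; compare \cite{Sta63}.

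In Section~\ref{s:primes} we define the configurations of primes that we need and show that almost all conductors contain one. Each configuration determines a cyclic field $k$. In Sections~\ref{s:pres} and~\ref{s:rel} we present $G(k_\infty)$ and prove that its relation module is free, leaving a computation with Hilbert series to the appendix. In Section~\ref{s:up} we pass from $k$ to other fields and prove (a) and (b). Part (c) is proved in Section~\ref{s:units}, and Section~\ref{s:ex} contains the example.

\section{Admissible sets of primes}\label{s:primes}

Throughout, subgroups and ideals of profinite objects are closed, generation is meant topologically, and homomorphisms are continuous. An extension that is unramified outside a set of primes is unramified at the infinite places.

\begin{definition}\label{d:adm}
An ordered set $S=(q_1,\dots,q_8)$ of distinct primes is \emph{admissible} if there are characters $\chi_1,\dots,\chi_8:\gal(\overline\Q|\Q)\to\F_p$ with the following properties.
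\begin{enumerate}[label=(\roman*)]
\item If $p$ is odd, then $q_j\equiv1+p\bmod p^2$, the character $\chi_j$ has conductor $q_j$, and $\chi_j(\frob_p)$ equals $0$ for $j\le4$ and $1$ for $j\ge5$.
\item If $p=2$, then $\chi_j$ is the character of $\Q(\sqrt{q_j})$, and $q_j\equiv5\bmod8$ for $j\le4$, while $q_j\equiv3\bmod8$ for $j\ge5$.
\item Put $\ell_{ij}=\chi_j(\frob_{q_i})$ for $i\ne j$. Then, for some $\alpha,\beta\in\F_p$,
\[ (\ell_{ij})_{1\le i\le8,\;1\le j\le4}=
\begin{pmatrix}
*&\alpha&0&0\\ \alpha&*&0&0\\ 0&0&*&\beta\\ 0&0&\beta&*\\
1&1&0&0\\ 1&1&0&0\\ 0&0&1&1\\ 0&0&1&1
\end{pmatrix}. \]
\end{enumerate}
We denote by $k_S$ the field cut out by $\chi_1+\dots+\chi_8$. It is a real cyclic field of degree $p$ and conductor $q_1\cdots q_8$.
\end{definition}

No condition is imposed on $\ell_{ij}$ for $j\ge5$.

\begin{lemma}\label{l:cheb}
An admissible set can be built by choosing $q_1,\dots,q_8$ in turn, where $q_i$ is an arbitrary element of a set of primes of positive density that depends only on $q_1,\dots,q_{i-1}$.
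\end{lemma}

\begin{proof}
At each step we exclude the primes already chosen and impose the congruence in (i) or (ii).

For $i\le4$ we require $q_i\equiv1\bmod q_1\cdots q_{i-1}$. If $p$ is odd, we also require $p,q_1,\dots,q_{i-1}$ to be $p$-th powers modulo $q_i$. This gives the first four rows of the matrix, with $\alpha=\beta=0$; for $p=2$ we use quadratic reciprocity.

Now fix $\chi_1,\dots,\chi_4$. For $i\ge5$ the $i$-th row is a congruence condition on $q_i$ modulo $q_1q_2q_3q_4$. If $p$ is odd, we also require that $p$ is not a $p$-th power modulo $q_i$, and we normalize $\chi_i$ by $\chi_i(\frob_p)=1$.

For $p=2$ all the conditions are congruences to coprime moduli. For odd $p$ they prescribe a Frobenius element in a cyclotomic field and in a Kummer extension of $\Q(\zeta_p)$ generated by $p$-th roots of rational numbers. These two fields are linearly disjoint over $\Q(\zeta_p)$, because $\gal(\Q(\zeta_p)|\Q)$ acts trivially on the first Galois group and by a nontrivial character on the second. The lemma now follows from Chebotarev's theorem.
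\end{proof}

\begin{proposition}\label{p:density}
Almost every cyclic field of degree $p$, and almost every cyclotomic field, is ramified at all the primes of some admissible set.
\end{proposition}

\begin{proof}
Let $\mathcal Q$ be the set of odd primes $q\equiv1\bmod p$. In both families, for $q$ in any finite subset of $\mathcal Q$, the conditions ``$q$ ramifies'' are asymptotically independent. Their densities are $\pi_q=1/q$ for cyclotomic fields and $\pi_q=(p-1)/(q+p-1)$ for cyclic fields of degree $p$; see \cite{Woo10} for the latter.

Consider a random subset of $\mathcal Q$ that contains each $q$ independently with probability $\pi_q$. The sum of $\pi_q$ over a set of primes of positive density diverges, so the random set meets any given such subset of $\mathcal Q$ almost surely. Only countably many sets occur in Lemma~\ref{l:cheb}. Hence the random set almost surely meets all of them, and so contains an admissible set.

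Given $\varepsilon>0$, there is therefore an $x$ such that, with probability at least $1-\varepsilon$, it contains an admissible set of primes smaller than $x$. This event involves finitely many primes, so its probability is the density of the corresponding set of fields.
\end{proof}

\section{A presentation over $\Q_\infty$}\label{s:pres}

From now on we fix an admissible set $S$ and put $k=k_S$ and $\Gamma=\gal(\Q_\infty|\Q)$. By the congruences in Definition~\ref{d:adm}, every $q_i$ is inert in $\Q_\infty$. Recall that $\Q_\infty$ is the maximal pro-$p$ extension of $\Q$ unramified outside $p$. Indeed, by the Kronecker--Weber theorem the Galois group of that extension has procyclic abelianization $\Gamma$.

Let $\mathfrak G$ be the Galois group of the maximal pro-$p$ extension of $\Q$ unramified outside $S\cup\{p\}$, and let $P$ be the kernel of $\mathfrak G\to\Gamma$. Choose a generator $x_i\in P$ of an inertia group above $q_i$ with $\chi_i(x_i)=1$. Then $\chi_j(x_i)=0$ for $j\ne i$. The following fact is well known.

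\begin{lemma}\label{l:free}
The group $P$ is the free pro-$p$ group on $x_1,\dots,x_8$.
\end{lemma}

\begin{proof}
Since $q_i$ is inert in $\Q_\infty$, the inertia groups above $q_i$ are conjugate in $P$. The normal closure of the $x_i$ in $P$ therefore cuts out a Galois extension of $\Q$ unramified outside $p$, and so it equals $P$. By the Frattini argument the $x_i$ generate $P$. The characters $\chi_j$ show that they form a minimal generating set.

Let $d$ and $d'$ be the numbers of generators and relations in a minimal presentation of $\mathfrak G$. Shafarevich's inequality gives $d'\le d-1$; see \cite[Chapter X, \S7]{NSW08}. The presentation yields an exact sequence
\[ \F_p[[\mathfrak G]]^{d'}\longrightarrow\F_p[[\mathfrak G]]^{d}\longrightarrow\F_p[[\mathfrak G]]\longrightarrow\F_p\longrightarrow0. \]
Taking $P$-coinvariants, we obtain a complex $\Omega^{d'}\to\Omega^d\to\Omega$ over the discrete valuation ring $\Omega=\F_p[[\Gamma]]$. Its homology groups in degrees $0$ and $1$ are $\F_p$ and $H_1(P,\F_p)$, which are finite. Hence the first map has rank $d-1\ge d'$, and so it is injective. The group $H_2(P,\F_p)$ is a quotient of its kernel. Thus it vanishes and $P$ is free.
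\end{proof}

Let $\cF=\gal(\cM|\Q)$ be the quotient of $\mathfrak G$ by the normal closure of $x_1^p,\dots,x_8^p$. The field $\cM$ is the maximal pro-$p$ extension of $k$ unramified outside $p$. As above, this normal closure may be taken in $P$. Therefore
\[ F=\gal(\cM|\Q_\infty)=\langle x_1,\dots,x_8\mid x_1^p,\dots,x_8^p\rangle \]
is a free pro-$p$ product of eight groups of order $p$. The open normal subgroup $F_0=\gal(\cM|k_\infty)$ meets each factor trivially. By the Kurosh theorem \cite[Chapter IV, \S2]{NSW08}, it is free of finite rank.

We turn to the ramification above $p$. Let $D$ be the Galois group of the maximal pro-$p$ extension of $\Q_p$. A fixed embedding $\overline\Q\to\overline\Q_p$ gives a homomorphism $D\to\cF$, and we denote an element of $D$ and its image by the same letter. Let $J\subset D$ be the subgroup that fixes the cyclotomic and the unramified $\Z_p$-extensions of $\Q_p$. Thus $D/J\cong\Z_p^2$, and $J$ is the inertia group over the cyclotomic $\Z_p$-extension.

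Choose $\gamma\in D$ acting on the cyclotomic extension through $\zeta\mapsto\zeta^{1+p}$ and trivially on the unramified one. Choose $y\in D$ acting trivially on the cyclotomic extension and as the Frobenius on the unramified one. If $p$ is odd, put
\[ \rho=\gamma y\gamma^{-1}y^{-1}. \]
If $p=2$, the group $J$ does not fix $\sqrt{-1}$. In this case we let $\rho\in J$ be an element that moves $\sqrt{-1}$, and we choose $\gamma$ and $y$ so that they fix $\sqrt{-1}$.

The image of $\gamma$ generates $\Gamma$, while $y$ and $\rho$ map into $F$. For $p=2$, the prime $q_j$ is $5$ or $-5$ times a square in $\Q_2$, according as $j\le4$ or $j\ge5$. Definition~\ref{d:adm} therefore gives $\chi_j(\gamma)=0$ for all $j$ and all $p$, and
\begin{equation}\label{e:values}
\begin{aligned}
(\chi_j(y))_j&=(0,0,0,0,1,1,1,1) &&\text{if $p$ is odd,}\\
(\chi_j(\rho))_j&=(0,0,0,0,1,1,1,1),\quad(\chi_j(y))_j=(1,\dots,1) &&\text{if $p=2$.}
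\end{aligned}
\end{equation}

\begin{lemma}\label{l:local}
The group $J$ is the normal closure of $\rho$ in $D$.
\end{lemma}

\begin{proof}
If $p$ is odd, then $\Q_p^\times/\Q_p^{\times p}$ has dimension $2$. So $D$ is generated by $\gamma$ and $y$, and the assertion is clear.

Let $p=2$. The group $H^2(D/J,\F_2)$ is generated by the cup product of the characters of $\Q_2(\sqrt2)$ and $\Q_2(\sqrt5)$. Its inflation to $D$ is nonzero, since the Hilbert symbol $(2,5)_2$ equals $-1$. The five term sequence then gives
\[ H^1(J,\F_2)^D\cong H^1(D,\F_2)/H^1(D/J,\F_2). \]
This space is spanned by the character of $\Q_2(\sqrt{-1})$, which does not vanish on $\rho$. Hence $\rho$ generates $J/J^2[J,D]$, as required.
\end{proof}

Let $R$ be the normal closure of $\rho$ in $\cF$. Since $p$ is unramified in $k$, we have $R\subset F_0$. By Lemma~\ref{l:local}, the group $R$ is generated by the inertia groups of $\cM|k_\infty$, so its fixed field is $L=\cL(k_\infty)$. We put
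\[ \cG=\cF/R=\gal(L|\Q),\qquad N=F/R=\gal(L|\Q_\infty), \]
and we note that $G(k_\infty)=F_0/R$.

\section{The relation module}\label{s:rel}

In this section we prove that $R^{\mathrm{ab}}$ is a free $\Z_p[[\cG]]$-module. Put $X_i=x_i-1$. By the Magnus isomorphism, $\widehat B=\F_p[[F]]$ is the completion of the graded algebra
\[ B=\F_p\langle X_1,\dots,X_8\rangle/(X_1^p,\dots,X_8^p). \]
A basis of $B$ is given by the \emph{reduced words}, those without a subword $X_i^p$. Let $I$ be the augmentation ideal of $\widehat B$. For $g\in F$ we have
\begin{equation}\label{e:lin}
g-1\equiv\sum_j\chi_j(g)X_j\bmod I^2.
\end{equation}

The \emph{bidegree} of a word is the pair formed by its length and by the number of its letters that belong to $\{X_5,\dots,X_8\}$. We order bidegrees lexicographically, so that each one has finitely many predecessors. The \emph{initial form} $\ini(f)$ of a nonzero $f\in\widehat B$ is its nonzero component of least bidegree. We have $\ini(fg)=\ini(f)\ini(g)$ whenever the right-hand side is nonzero.

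Write $[a,b]=ab-ba$ in $B$, and put
\[ U_1=X_1+X_2,\quad U_2=X_3+X_4,\quad W_1=X_5+X_6,\quad W_2=X_7+X_8. \]
For $s=1,2$ and $n\ge0$ define
\[ Z_{s,0}=W_s,\qquad Z_{s,n+1}=[Z_{s,n},U_s],\qquad Z_n=Z_{1,n}+Z_{2,n}. \]
The element $Z_n$ has bidegree $(n+1,1)$. Let $e=1$ if $p$ is odd and $e=0$ if $p=2$. Let $\fz$ be the two-sided ideal of $B$ generated by the $Z_n$ with $n\ge e$. The next statement is proved in Appendix~\ref{app}.

\begin{proposition}\label{p:basis}
There is a family $\cC$ of bihomogeneous elements of $B$, containing $1$, such that the elements
\[ c\quad\text{and}\quad cZ_nw\qquad(c\in\cC,\ n\ge e,\ w\text{ a reduced word}) \]
are distinct and form a basis of $B$.
\end{proposition}

Let $\phi$ be the automorphism of $\widehat B$ induced by $g\mapsto\gamma g\gamma^{-1}$, and put
\[ \xi_n=(\phi-1)^n(\rho-1),\qquad n\ge0. \]

\begin{lemma}\label{l:initial}
For every $n\ge0$ we have $\ini(\xi_n)=Z_{n+e}$.
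\end{lemma}

\begin{proof}
Let $\sigma_i\in\cF$ be a Frobenius element at the prime above $q_i$ used to define $x_i$. Then $\sigma_ix_i\sigma_i^{-1}=x_i^{q_i}=x_i$. The image of $\sigma_i$ in $\Gamma$ is that of $\gamma^{u}$ for some $u\in1+p\Z_p$. Hence $\sigma_i^{1/u}=y_i\gamma$ with $y_i\in F$ and $\chi_j(y_i)=\ell_{ij}$ for $j\ne i$. It follows that $\phi(x_i)=y_i^{-1}x_iy_i$, and \eqref{e:lin} gives
\[ (\phi-1)X_i=y_i^{-1}(X_iy_i-y_iX_i)\equiv\sum_{j\ne i}\ell_{ij}[X_i,X_j]\bmod I^3. \]
Since $\phi$ is a ring automorphism, $\phi-1$ maps $I^m$ into $I^{m+1}$. On $B=\bigoplus I^m/I^{m+1}$ it induces the derivation $\delta$ with $\delta X_i=\sum_{j\ne i}\ell_{ij}[X_i,X_j]$.

We now use \eqref{e:values}. If $p=2$, then $\rho-1\equiv Z_0\bmod I^2$. If $p$ is odd, then $y-1\equiv Z_0\bmod I^2$, and so $\rho-1=(\phi(y)-y)y^{-1}\equiv\delta Z_0\bmod I^3$. In both cases
\[ \xi_n\equiv\delta^{n+e}Z_0\bmod I^{n+e+2}. \]

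Write $\delta=\delta_0+\delta_1$, where the derivations $\delta_0$ and $\delta_1$ have bidegrees $(1,0)$ and $(1,1)$. Thus $\delta_0X_i=\sum_{j\le4,\,j\ne i}\ell_{ij}[X_i,X_j]$. Condition (iii) of Definition~\ref{d:adm} gives
\[ \delta_0U_s=0,\qquad\delta_0W_s=[W_s,U_s]\qquad(s=1,2). \]
Therefore $\delta_0^{n+e}Z_0=Z_{n+e}$, which is nonzero by Proposition~\ref{p:basis}. All terms of $\delta^{n+e}Z_0$ that involve $\delta_1$ have larger bidegree.
\end{proof}

\begin{theorem}\label{t:rel}
The following statements hold.
\begin{enumerate}[label=(\alph*)]
\item The group $R^{\mathrm{ab}}$ is a free $\Z_p[[\cG]]$-module of rank one, generated by $\rho$.
\item The element $y$ has infinite order in $\cG$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{l:initial}, the initial forms of the elements $c$ and $c\xi_nw$, with $n\ge0$, constitute the basis of Proposition~\ref{p:basis}. By successive approximation along the ordered set of bidegrees, every element of $\widehat B$ has a unique expansion
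\begin{equation}\label{e:exp}
\sum_{c\in\cC}\lambda_cc+\sum_{c\in\cC,\;n\ge0}c\,\xi_nf_{c,n},\qquad\lambda_c\in\F_p,\quad f_{c,n}\in\widehat B.
\end{equation}
Let $\fa$ be the set of elements for which all the $\lambda_c$ vanish. It is a closed right ideal, and the initial forms of its nonzero elements lie in $\fz$.

It is also a left ideal. Indeed, given $f\in\widehat B$ and $c\in\cC$, write $fc=\sum\lambda_{c'}c'+a$ with $a\in\fa$. Then $fc\xi_n=\sum\lambda_{c'}c'\xi_n+a\xi_n$ lies in $\fa$. Hence $\fa$ is the two-sided ideal generated by the $\xi_n$.

The group $R$ is the normal closure in $F$ of the elements $\phi^n(\rho)$ with $n\ge0$. The elements $\phi^n(\rho)-1$ span the same space as the $\xi_n$. We conclude that $\widehat B/\fa=\F_p[[N]]$, and that $\cC$ is a topological basis of this algebra.

The ideal $\fa I$ consists of the elements of $\fa$ for which all the $f_{c,n}$ in \eqref{e:exp} lie in $I$. So the elements $c\xi_n$ form a topological basis of $\fa/\fa I$. In other words, the map
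\begin{equation}\label{e:prod}
\prod_{n\ge0}\F_p[[N]]\longrightarrow\fa/\fa I,\qquad(\alpha_n)\longmapsto\sum_n\alpha_n\xi_n,
\end{equation}
is bijective.

Now $g\mapsto g-1$ defines a homomorphism $R^{\mathrm{ab}}/p\to\fa/\fa I$. It transforms conjugation by an element of $F$ into left multiplication by that element, and conjugation by $\gamma$ into $\phi$. Every $\alpha\in\F_p[[\cG]]$ can be written as $\sum_n\alpha_n(\gamma-1)^n$ with $\alpha_n\in\F_p[[N]]$, and then $\alpha\cdot\rho$ is sent to $\sum_n\alpha_n\xi_n$. By \eqref{e:prod}, the relation $\alpha\cdot\rho=0$ implies $\alpha=0$.

Thus the surjection $\Z_p[[\cG]]\to R^{\mathrm{ab}}$ defined by $\rho$ is an isomorphism modulo $p$. The group $R$ is free, being a subgroup of $F_0$, so $R^{\mathrm{ab}}$ is torsion free. The kernel of the surjection therefore vanishes modulo $p$, and it is zero by Nakayama's lemma. This proves (a).

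We prove (b). If $p$ is odd, then $\ini(y-1)=W_1+W_2$, and the substitution $X_1=\dots=X_4=0$ kills $\fz$. If $p=2$, then $\ini(y-1)=U_1+U_2$, and the substitution $X_5=\dots=X_8=0$ kills $\fz$. In each case the substitution fixes the powers of $\ini(y-1)$. These powers are nonzero, since they contain words in which two letters alternate. So none of them lies in $\fz$, and $y^{p^m}-1=(y-1)^{p^m}$ does not lie in $\fa$ for any $m$.
\end{proof}

\begin{corollary}\label{c:seed}
The $\Z_p$-module $H_2(G(k_\infty),\Z_p)$ has infinite rank.
\end{corollary}

\begin{proof}
Since $F_0$ is free, Hopf's formula identifies this module with the kernel of $R/[R,F_0]\to F_0^{\mathrm{ab}}$. The target is finitely generated over $\Z_p$. By Theorem~\ref{t:rel}, the source is isomorphic to $\Z_p[[\gal(k_\infty|\Q)]]$.
\end{proof}

\section{Passing to finite extensions}\label{s:up}

For a ramified extension $M'|M$, the natural map $G(M')\to G(M)$ need not be injective. Nevertheless a corestriction argument is available in degree two.

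\begin{proposition}\label{p:cor}
Let $M'|M$ be an extension of number fields of degree $m$. Then the kernel of
\[ H^2(G(M),\Q_p/\Z_p)\longrightarrow H^2(G(M'),\Q_p/\Z_p) \]
is annihilated by $m$.
\end{proposition}

\begin{proof}
Let $\fg$, $\fg'$ and $\mathfrak n$ be the absolute Galois groups of $M$, $M'$ and $\cL(M)$. Let $c$ be a normalized $2$-cocycle of $G(M)$ whose class is in the kernel, and regard it as a cocycle of $\fg$. By Tate's theorem $H^2(\fg,\Q_p/\Z_p)=0$; see \cite[\S6]{Ser77}. So $c=dt$ for a continuous map $t:\fg\to\Q_p/\Z_p$. We have
\begin{equation}\label{e:add}
t(gh)=t(g)+t(h)\qquad\text{if $g\in\mathfrak n$ or $h\in\mathfrak n$.}
\end{equation}
In particular, the restriction of $t$ to $\mathfrak n$ is a homomorphism that is invariant under conjugation by $\fg$. Note that $\mathfrak n$ contains all inertia groups, including those at the infinite places.

Let $v$ be a place of $M$. On a decomposition group at $v$, the cocycle $c$ is inflated from the unramified quotient. This quotient is $\widehat\Z$ or trivial, so $c=du_v$ for a cochain $u_v$ that vanishes on the inertia group. Then $\theta_v=t-u_v$ is a local character that agrees with $t$ on the inertia group.

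By hypothesis, on $\fg'$ we have $c=ds$ for a cochain $s$ inflated from $G(M')$. Then $\psi=t-s$ is a character of $\fg'$ that agrees with $t$ on all inertia groups of $\fg'$. Hence, for every place $w$ of $M'$ above $v$, the local character $\psi_w$ differs from the restriction of $\theta_v$ by an unramified character. Local corestriction preserves unramified characters. It follows that
\[ (\cores\psi)_v=\sum_{w|v}\cores\psi_w \]
differs from $m\theta_v$ by an unramified character.

The cochain $t'=mt-\cores\psi$ satisfies $dt'=mc$ and \eqref{e:add}, and it vanishes on all inertia groups. Its restriction to $\mathfrak n$ cuts out an unramified $p$-extension of $\cL(M)$, and is therefore zero. By \eqref{e:add}, the map $t'$ factors through $G(M)$. So $mc$ is a coboundary on $G(M)$.
\end{proof}

\begin{theorem}\label{t:main}
Let $S$ be an admissible set. Let $K$ be a number field in which all ramification indices above the primes of $S$ are divisible by $p$. Then $G(K_\infty)$ is not finitely presented.
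\end{theorem}

\begin{proof}
Put $K'=Kk$ and $m=[K':k]$. The degree of $K'k_n|k_n$ divides $m$ for every $n$. We apply Proposition~\ref{p:cor} to these extensions, pass to the direct limit and take Pontryagin duals. We find that the cokernel of
\[ H_2(G(K'_\infty),\Z_p)\longrightarrow H_2(G(k_\infty),\Z_p) \]
is annihilated by $m$. By Corollary~\ref{c:seed}, the module $H_2(G(K'_\infty),\Z_p)$ has infinite rank. Hence $G(K'_\infty)$ is not finitely presented.

The field $k$ is real, unramified outside $S$, and tamely ramified with index $p$ at the primes of $S$. By Abhyankar's lemma, $K'|K$ is an unramified cyclic extension of degree $1$ or $p$. So $G(K'_\infty)$ is an open subgroup of $G(K_\infty)$. Since open subgroups of finitely presented pro-$p$ groups are finitely presented, the theorem follows.
\end{proof}

Admissible sets exist by Lemma~\ref{l:cheb}, so this proves part (b) of the theorem in the introduction. If a prime $q\equiv1\bmod p$ ramifies in a cyclic field of degree $p$ or in a cyclotomic field, then its ramification index is divisible by $p$. Part (a) therefore follows from Theorem~\ref{t:main}, Proposition~\ref{p:density} and the Ferrero--Washington theorem.

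\section{Norm coherent units}\label{s:units}

In this section we compute the Schur multiplier. We first show that the field $L$ carries no nontrivial norm coherent sequence of units modulo $p$-th powers. We then argue as in Schmidt's work on the $K(\pi,1)$ property \cite{Sch07}.

We call $\cK$ a \emph{$p$-tower} if it is a Galois pro-$p$ extension of $\Q$ that contains $\Q_\infty$ and is ramified at finitely many places. Let $\Sigma$ be a finite set containing these places, together with $p$ and $\infty$. Let $\Q_\Sigma$ be the maximal extension of $\Q$ in which only places of $\Sigma$ ramify. For a number field $M\subset\cK$, Kummer theory gives
\[ H^1(\gal(\Q_\Sigma|M),\mu_p)=\{a\in M^\times: v(a)\equiv0\bmod p\text{ for $v$ not above $\Sigma$}\}/M^{\times p}. \]

\begin{definition}
We denote by $\cH(\cK)$ the inverse limit of these finite groups under the norm maps, where $M$ runs over the finite Galois extensions of $\Q$ contained in $\cK$.
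\end{definition}

Let $(a_M)\in\cH(\cK)$. If a prime has infinite residue degree in $\cK$, then norm coherence shows that the valuations of every $a_M$ above this prime are divisible by $p$. This applies to all primes different from $p$. In particular, $\cH(\cK)$ does not depend on $\Sigma$.

\begin{lemma}\label{l:dev}
Let $\cK\subset\cK'$ be $p$-towers.
\begin{enumerate}[label=(\alph*)]
\item If $\cH(\cK)=0$, then $\cH(\cK')=0$.
\item The localization map $\cH(\cK)\to\varprojlim_M\prod_{v|p}M_v^\times/M_v^{\times p}$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $T_{\cK}=\F_p[[\gal(\cK|\Q)]]\otimes\mu_p$. By Shapiro's lemma, the localization map is
\[ H^1(\gal(\Q_\Sigma|\Q),T_{\cK})\longrightarrow H^1(\Q_p,T_{\cK}). \]
Moreover, $H^0(\Q_p,T_{\cK})=\varprojlim\prod_{v|p}\mu_p(M_v)$ vanishes, because the local degrees are unbounded powers of $p$.

We claim that the vanishing of $\cH$ and the injectivity of localization both pass from $\cK$ to $\cK'$. The field $\cK'$ is the union of a chain of $p$-towers that starts with $\cK$ and has steps of degree $p$. Both properties are preserved by inverse limits, so we may assume that $[\cK':\cK]=p$. A generator $\sigma$ of $\gal(\cK'|\cK)$ is then central in $\gal(\cK'|\Q)$. The submodules $(\sigma-1)^iT_{\cK'}$ form a finite filtration of $T_{\cK'}$ whose quotients are isomorphic to $T_{\cK}$. For each step
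\[ 0\longrightarrow T'\longrightarrow T\longrightarrow T_{\cK}\longrightarrow0 \]
of the filtration, the sequence of global $H^1$ groups is exact in the middle, and $H^1(\Q_p,T')\to H^1(\Q_p,T)$ is injective. The claim follows by induction. This proves (a) and reduces (b) to the case $\cK=\Q_\infty$.

Let $M=\Q_n$ and let $\fp$ be its prime above $p$. The maximal pro-$p$ extension of $M$ unramified outside $p$ is $\Q_\infty$. By class field theory, the class number of $M$ is prime to $p$ and the map
\[ O_M^\times/O_M^{\times p}\longrightarrow O_{M_\fp}^\times/O_{M_\fp}^{\times p} \]
has a cokernel of dimension $1$. The two spaces have dimensions $p^n-1$ and $p^n$ if $p$ is odd, and $2^n$ and $2^n+1$ if $p=2$. So the map is injective. If $(a_M)$ is in the kernel of localization, then all valuations of $a_M$ are divisible by $p$. Hence $a_M$ is represented by a unit, and it is trivial.
\end{proof}

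\begin{proposition}\label{p:nounits}
We have $\cH(L)=0$.
\end{proposition}

\begin{proof}
Let $a=(a_M)\in\cH(L)$. By Theorem~\ref{t:rel}(b), the kernel of $D\to\cG$ is exactly $J$. Hence $p$ also has infinite residue degree in $L$, and all valuations of every $a_M$ are divisible by $p$.

Fix $M$, and let $\fp$ be the prime of $M$ given by our embedding into $\overline\Q_p$. Let $D_M\supset J$ be the kernel of $D\to\gal(M|\Q)$. Let $\theta:D_M\to\F_p$ be any character, which we also regard as a character of $M_\fp^\times$. We will show that $\theta(a_M)=0$.

Define $f:\gal(M|\Q)\to\F_p$ by $f(d|_M)=\theta(d\rho d^{-1})$ for $d\in D$, and by $f=0$ outside the decomposition group of $\fp$. This is well defined, since $\theta$ is invariant under conjugation by $D_M$. By Theorem~\ref{t:rel}(a), there is a character $\psi:R\to\F_p$ with $\psi(g\rho g^{-1})=f(g|_M)$ for all $g\in\cF$. The elements $d\rho d^{-1}$ generate $J$ by Lemma~\ref{l:local}. Hence, for all $j\in J$,
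\begin{equation}\label{e:psi}
\psi(gjg^{-1})=\begin{cases}\theta(j),&\text{if $g|_M=1$,}\\ 0,&\text{if $g\fp\ne\fp$.}\end{cases}
\end{equation}

By continuity, $\psi$ extends to a character of $\gal(\cM|M')$ for some finite Galois extension $M'$ of $\Q$ with $Mk\subset M'\subset L$. This character is unramified outside $p$. The group $J$ is the intersection of the groups $D_{M''}$ for $M''\subset L$, and $M'$ has finitely many primes above $p$. So, by \eqref{e:psi} and compactness, after enlarging $M'$ we have
\[ \psi_w=\theta\circ N_{M'_w|M_\fp}\quad\text{for $w|\fp$},\qquad\psi_w=0\quad\text{for the other $w|p$}. \]
At a place $w\nmid p$ the character $\psi_w$ is unramified, and so it kills $a_{M'}$. The reciprocity law now gives
\[ 0=\sum_w\psi_w(a_{M'})=\sum_{w|\fp}\theta\bigl(N_{M'_w|M_\fp}a_{M'}\bigr)=\theta(a_M). \]

Since $\theta$ is arbitrary, $a_M$ is a $p$-th power in $M_\fp$. The same holds for the Galois conjugates of $a$, so $a_M$ is a $p$-th power at every prime above $p$. Lemma~\ref{l:dev}(b) shows that $a=0$.
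\end{proof}

We recall the form of Artin--Verdier duality that we need; see \cite{Bie87} and \cite[Section 2]{AC23}. For a number field $M$, let $Y_M$ be $\operatorname{Spec}O_M$ together with the infinite places, endowed with the Artin--Verdier topology. Its connected finite coverings correspond to the extensions of $M$ that are unramified at all places. The groups $H^i(Y_M,\Z/p^m)$ vanish for $i>3$. For $i=1,2,3$ they are dual to
\[ \cl_M/p^m,\qquad V_m(M),\qquad\mu_{p^m}(M) \]
respectively, and pull-back is dual to the norm. Here $V_m(M)\subset M^\times/M^{\times p^m}$ consists of the classes all of whose valuations are divisible by $p^m$. It lies in an exact sequence
\begin{equation}\label{e:V}
0\longrightarrow O_M^\times/O_M^{\times p^m}\longrightarrow V_m(M)\longrightarrow\cl_M[p^m]\longrightarrow0.
\end{equation}

\begin{theorem}\label{t:schur}
Let $K$ be a finite Galois $p$-extension of $\Q$ that is ramified at all the primes of an admissible set. Then $G(K_\infty)$ has cohomological dimension $2$, and
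\[ H_2(G(K_\infty),\Z_p)\cong\varprojlim_n\,\bigl(O_{K_n}^\times\otimes\Z_p\bigr). \]
\end{theorem}

\begin{proof}
The field $\cK=\cL(K_\infty)$ is a $p$-tower. It contains $k$ by Abhyankar's lemma, and hence it contains $L$. By Proposition~\ref{p:nounits} and Lemma~\ref{l:dev}(a), we have $\cH(\cK)=0$. We claim that
\[ \varinjlim_{M\subset\cK}H^i(Y_M,\Z/p^m)=0\qquad\text{for all $i\ge1$ and $m\ge1$.} \]
By d\'evissage we may assume that $m=1$. For $i=1$ the claim holds because $\cK$ has no unramified cyclic extension of degree $p$. For $i=2$ the dual group is $\varprojlim V_1(M)\subset\cH(\cK)=0$. For $i=3$ the dual group is $\varprojlim\mu_p(M)$, which vanishes because the norm in an extension of degree $p$ kills $\mu_p$.

We take the direct limit over $n$ of the Hochschild--Serre spectral sequences for the unramified extensions $\cL(K_n)|K_n$. By the claim it degenerates, and gives
\[ H^i(G(K_\infty),\Z/p^m)\cong\varinjlim_nH^i(Y_{K_n},\Z/p^m)\qquad\text{for all $i$.} \]
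For $i=3$ and $m=1$ the right-hand side is dual to $\varprojlim\mu_p(K_n)=0$. So the cohomological dimension is at most $2$. It is not smaller, because an open subgroup has nonzero $H_2$, by the proof of Theorem~\ref{t:main}.

For $i=2$ we dualize and pass to the limit over $m$, obtaining
\[ H_2(G(K_\infty),\Z_p)\cong\varprojlim_n\varprojlim_mV_m(K_n). \]
In \eqref{e:V} the transition maps on the groups $\cl_{K_n}[p^m]$ are multiplication by $p$, so their limit over $m$ is zero. Therefore $\varprojlim_mV_m(K_n)=O_{K_n}^\times\otimes\Z_p$.
\end{proof}

Together with Proposition~\ref{p:density}, this proves part (c) of the theorem in the introduction.

\section{Further remarks and an example}\label{s:ex}

\begin{remark}
Every number field $K$ has a cyclic extension $K'$ of degree $p$ for which $G(K'_\infty)$ is not finitely presented. Indeed, by Lemma~\ref{l:cheb} we can choose $S$ with $q_1$ unramified in $K$, and Theorem~\ref{t:main} applies to $K'=Kk_S$.
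\end{remark}

\begin{remark}
Let $K$ be an abelian field as in Theorem~\ref{t:main}. The group $H^2(G(K_\infty),\F_p)=\varinjlim H^2(G(K_n),\F_p)$ is infinite. Hence the number of relations of the $p$-class field tower group $G(K_n)$ tends to infinity with $n$, although its number of generators is bounded.
\end{remark}

\begin{remark}
The method needs tame ramification of index divisible by $p$. It does not decide the question for quadratic fields when $p$ is odd, nor for $\Q(\zeta_p)$.
\end{remark}

\subsection*{Example}
Let $p=2$ and $S=(5,13,29,61,83,683,211,251)$. The first four primes are congruent to $5$ and the last four to $3$ modulo $8$. For $j\le4$, quadratic reciprocity gives $(-1)^{\ell_{ij}}=\bigl(\frac{q_i}{q_j}\bigr)$. The table lists the residue of $q_i$ modulo $q_j$, with the quadratic non-residues in bold.

\begin{center}
\begin{tabular}{|c||c|c|c|c|}
\hline
$q_i$ & mod $5$ & mod $13$ & mod $29$ & mod $61$\\
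\hline\hline
$5$ & & $\mathbf5$ & $5$ & $5$\\
$13$ & $\mathbf3$ & & $13$ & $13$\\
$29$ & $4$ & $3$ & & $\mathbf{29}$\\
$61$ & $1$ & $9$ & $\mathbf3$ & \\
$83$ & $\mathbf3$ & $\mathbf5$ & $25$ & $22$\\
$683$ & $\mathbf3$ & $\mathbf7$ & $16$ & $12$\\
$211$ & $1$ & $3$ & $\mathbf8$ & $\mathbf{28}$\\
$251$ & $1$ & $4$ & $\mathbf{19}$ & $\mathbf7$\\
\hline
\end{tabular}
\end{center}

So $S$ is admissible, with $\alpha=\beta=1$. Let $d$ be any squarefree integer, positive or negative, that is divisible by these eight primes, and let $K=\Q(\sqrt d)$. Then $G(K_\infty)$ is a finitely generated pro-$2$ group of cohomological dimension $2$ that is not finitely presented.

\appendix
\section{A basis of the algebra $B$}\label{app}

We prove Proposition~\ref{p:basis}. Let $B_1$ be the subalgebra of $B$ generated by $X_1,X_2,X_5,X_6$, and let $B_2$ be the one generated by $X_3,X_4,X_7,X_8$. Then $B$ is the free product of $B_1$ and $B_2$. For $s=1,2$ let $A_s\subset B_s$ be the subalgebra generated by the $Z_{s,n}$ with $n\ge e$.

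\begin{lemma}\label{l:amalgam}
The algebra $A_s$ is the free associative algebra on the $Z_{s,n}$ with $n\ge e$. Moreover, $B_s$ is a free left $A_s$-module with a basis $\{1\}\cup T_s$, where $T_s$ consists of bihomogeneous elements of positive length.
\end{lemma}

\begin{proof}
By symmetry we may take $s=1$. A word in $U_1$ and $W_1$ is the sum of all reduced words obtained by replacing each $U_1$ by $X_1$ or $X_2$, and each $W_1$ by $X_5$ or $X_6$. There is at least one such reduced word, and different words in $U_1$ and $W_1$ give disjoint sets of reduced words. Hence $U_1$ and $W_1$ generate a free algebra.

Order its words of a given length lexicographically, with $W_1>U_1$. The largest word in $Z_{1,n}$ is $W_1U_1^n$. So the largest word in $Z_{1,n_1}\cdots Z_{1,n_r}$ is $W_1U_1^{n_1}\cdots W_1U_1^{n_r}$. These words are distinct, which proves the first assertion.

The algebra $B_1$ is a connected graded Hopf algebra in which the $X_i$ are primitive. We double all degrees, so that no signs occur. The $Z_{1,n}$ are primitive too, and so $A_1$ is a Hopf subalgebra. By \cite[Theorem 4.4]{MM65}, a connected graded Hopf algebra over a field is a free module over any graded Hopf subalgebra. Any homogeneous lift of a basis of $B_1/A_1^+B_1$ is then a basis of $B_1$ over $A_1$, where $A_1^+$ is the augmentation ideal. Since $A_1$ is bigraded, we can choose the lift to be bihomogeneous.
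\end{proof}

\begin{proof}[Proof of Proposition \ref{p:basis}]
Let $\cC$ be the family of products
\[ \eta\,\tau_1\cdots\tau_r,\qquad r\ge0, \]
where $\eta$ is a monomial in the $Z_{1,n}$ with $n\ge e$, and the $\tau_i$ lie alternately in $T_1$ and $T_2$, starting with either set.

We first show that $\cC$ spans $B/\fz$. Since $Z_{1,n}\equiv-Z_{2,n}\bmod\fz$ for $n\ge e$, the algebras $A_1$ and $A_2$ have the same image $A$ in $B/\fz$. The span of $\cC$ in $B/\fz$ is $\sum A\tau_1\cdots\tau_r$. The product $B_sA\tau_1\cdots\tau_r$ is contained in the image of $B_s\tau_2\cdots\tau_r$ if $r\ge1$ and $\tau_1\in T_s$, and in the image of $B_s\tau_1\cdots\tau_r$ otherwise. As $B_s=A_s+\sum_{\tau\in T_s}A_s\tau$, the span is stable under left multiplication by $B_1$ and by $B_2$. It contains $1$, so it is all of $B/\fz$.

Next let $\fz'=\sum_{c\in\cC,\,n\ge e}cZ_nB$. We show by induction on the length that $B$ is spanned by $\cC$ and $\fz'$. By the previous step, it suffices to treat a product $uZ_nw$, where $u$ and $w$ are words. The word $u$ is shorter than this product, so it lies in the span of $\cC$ and $\fz'$. Since $\fz'$ is a right ideal, we get $uZ_nw\in\fz'$. Thus the family in the proposition spans $B$.

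It remains to count its members of each length. Let $h$, $b$ and $a$ be the Hilbert series of $B$, $B_s$ and $A_s$ with respect to the length. Let $\vartheta$ and $\kappa$ be the generating series of $T_s$ and of the indexed family $\cC$, and put $z=\sum_{n\ge e}t^{n+1}$. The free product decomposition of $B$ and Lemma~\ref{l:amalgam} give
\[ \frac1h=\frac2b-1,\qquad\frac1a=1-z,\qquad b=a(1+\vartheta). \]
By the definition of $\cC$,
\[ \kappa=a\Bigl(1+\frac{2\vartheta}{1-\vartheta}\Bigr)=\frac{b}{1-\vartheta}. \]
Therefore
\[ \frac1\kappa=\frac{2-b/a}{b}=\frac2b-1+z=\frac1h+z. \]
The generating series of the family in the proposition is $\kappa+\kappa zh$, and the last identity says that this equals $h$. So in each length we have a spanning family whose cardinality is the dimension of the corresponding component of $B$. Hence it is a basis.
\end{proof}

\begin{thebibliography}{NSW08}

\bibitem[AC23]{AC23} Ahlqvist E. and Carlson M.: \emph{The \'etale cohomology ring of the ring of integers of a number field}, Res. Number Theory \textbf{9} (2023); arXiv:1803.08437.

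\bibitem[Ani82]{Ani82} Anick D.: \emph{Non-commutative graded algebras and their Hilbert series}, J. Algebra \textbf{78} (1982), 120--140.

\bibitem[Bie87]{Bie87} Bienenfeld M.: \emph{An \'etale cohomology duality theorem for number fields with a real embedding}, Trans. Amer. Math. Soc. \textbf{303} (1987), 71--96.

\bibitem[BLM13]{BLM13} Blondeau J., Lebacque P. and Maire C.: \emph{On the cohomological dimension of some pro-$p$-extensions above the cyclotomic $\Z_p$-extension of a number field}, Mosc. Math. J. \textbf{13} (2013), 601--619.

\bibitem[FW79]{FW79} Ferrero B. and Washington L.C.: \emph{The Iwasawa invariant $\mu_p$ vanishes for abelian number fields}, Ann. of Math. \textbf{109} (1979), 377--395.

\bibitem[For11]{For11} Forr\'e P.: \emph{Strongly free sequences and pro-$p$-groups of cohomological dimension $2$}, J. Reine Angew. Math. \textbf{658} (2011), 173--192.

\bibitem[HMR21]{HMR21} Hajir F., Maire C. and Ramakrishna R.: \emph{Deficiency of $p$-class tower groups and Minkowski units}, arXiv:2103.09508.

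\bibitem[Koc02]{Koc02} Koch H.: \emph{Galois theory of $p$-extensions}, Springer (2002).

\bibitem[Lab06]{Lab06} Labute J.: \emph{Mild pro-$p$-groups and Galois groups of $p$-extensions of $\Q$}, J. Reine Angew. Math. \textbf{596} (2006), 155--182.

\bibitem[MM65]{MM65} Milnor J. and Moore J.: \emph{On the structure of Hopf algebras}, Ann. of Math. \textbf{81} (1965), 211--264.

\bibitem[Miz07]{Miz07} Mizusawa Y.: \emph{On unramified pro-$p$ Galois groups over cyclotomic $\Z_p$-extensions --- a survey}, RIMS K\^oky\^uroku Bessatsu \textbf{B4} (2007), 223--233.

\bibitem[Miz10]{Miz10} Mizusawa Y.: \emph{On the maximal unramified pro-$2$-extension over the cyclotomic $\Z_2$-extension of an imaginary quadratic field}, J. Th\'eor. Nombres Bordeaux \textbf{22} (2010), 115--138.

\bibitem[Miz19]{Miz19} Mizusawa Y.: \emph{On pro-$p$ link groups of number fields}, Trans. Amer. Math. Soc. \textbf{372} (2019); arXiv:1707.00113.

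\bibitem[MO10]{MO10} Mizusawa Y. and Ozaki M.: \emph{Abelian $2$-class field towers over the cyclotomic $\Z_2$-extensions of imaginary quadratic fields}, Math. Ann. \textbf{347} (2010), 437--453.

\bibitem[NSW08]{NSW08} Neukirch J., Schmidt A. and Wingberg K.: \emph{Cohomology of number fields}, second edition, Springer (2008).

\bibitem[Oka06]{Oka06} Okano K.: \emph{Abelian $p$-class field towers over the cyclotomic $\Z_p$-extensions of imaginary quadratic fields}, Acta Arith. \textbf{125} (2006), 363--381.

\bibitem[Oza07]{Oza07} Ozaki M.: \emph{Non-abelian Iwasawa theory of $\Z_p$-extensions}, J. Reine Angew. Math. \textbf{602} (2007), 59--94.

\bibitem[Oza11]{Oza11} Ozaki M.: \emph{Construction of maximal unramified $p$-extensions with prescribed Galois groups}, Invent. Math. \textbf{183} (2011), 649--680.

\bibitem[Oza17]{Oza17} Ozaki M.: \emph{Non-abelian Iwasawa theory of $\Z_p$-extensions --- overview and outlook} (in Japanese), RIMS K\^oky\^uroku Bessatsu \textbf{B64} (2017), 313--330.

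\bibitem[Sch07]{Sch07} Schmidt A.: \emph{Rings of integers of type $K(\pi,1)$}, Doc. Math. \textbf{12} (2007), 441--471.

\bibitem[Ser77]{Ser77} Serre J.-P.: \emph{Modular forms of weight one and Galois representations}, in: Algebraic number fields (Durham, 1975), Academic Press (1977), 193--268.

\bibitem[Sha63]{Sha63} Shafarevich I.R.: \emph{Extensions with prescribed ramification points} (in Russian), Publ. Math. IH\'ES \textbf{18} (1963), 71--95.

\bibitem[Sha08]{Sha08} Sharifi R.: \emph{On Galois groups of unramified pro-$p$ extensions}, Math. Ann. \textbf{342} (2008), 297--308.

\bibitem[Sta63]{Sta63} Stallings J.: \emph{A finitely presented group whose $3$-dimensional integral homology is not finitely generated}, Amer. J. Math. \textbf{85} (1963), 541--543.

\bibitem[Vog26]{Vog26} Vogel D.: \emph{Mild $p$-class tower groups of imaginary quadratic fields}, arXiv:2608.17072.

\bibitem[Woo10]{Woo10} Wood M.M.: \emph{On the probabilities of local behaviors in abelian field extensions}, Compos. Math. \textbf{146} (2010), 102--128.

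\end{thebibliography}
\end{document}
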